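# Isometric-universal graphs for two forests in quadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baucher, Dross and Gavoille compute a smallest graph containing two $n$-vertex forests isometrically in time $O(n^{7/2}\log n)$. We give a Las Vegas algorithm with expected time $O(n^2)$, with no logarithmic or subpolynomial factor and no restriction on degrees. The same bound holds for largest common subtree and subtree isomorphism. The main ingredient is an $O(m\log n)$ algorithm for transshipment in dense graphs. We also prove their conjecture that their structure theorem for two trees extends to $k$-isometric embeddings from the threshold $k=n/2+o(n)$.

## 1. Introduction

A graph $U$ is *isometric-universal* for $F_1,F_2$ if it contains a copy of each in which all distances, including infinite ones, equal those in $U$. It is *minimum* if it has the fewest vertices, and *minimal* if no proper subgraph is isometric-universal. For trees, $\operatorname{lcs}(T_1,T_2)$ denotes the number of vertices of a largest common subtree.

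### Previous results

Baucher, Dross and Gavoille [3] compute a minimum isometric-universal graph in time $O(n^{5/2}\log n)$ for two trees, using Gupta and Nishimura [10], and in time $O(n^{7/2}\log n)$ for two forests.

For trees the problem is equivalent to largest common subtree. Droschinsky, Kriege and Mutzel [8] solve that problem in time $O(n^2\Delta)$ for maximum degree $\Delta$. For the special case of subtree isomorphism, Shamir and Tsur [14] obtain $O(n^{5/2}/\log n)$, or matrix multiplication time with randomization.

These algorithms repeatedly solve bipartite matching problems. Weighted matching and transshipment can now be solved in randomized time $(m+n^{1.5})\operatorname{polylog}n$ [6] and in deterministic time $m^{1+o(1)}$ [7, 5, 4]. Substituting them into the dynamic program of [8] gives $n^2\operatorname{polylog}n$ and $n^{2+o(1)}$ respectively, also for forests. We regard these as the bounds to beat.

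### New results

We use a word RAM with logarithmic word size and access to random integers. Our algorithms always return a correct answer.

**Theorem 1.** A minimum isometric-universal graph for two forests with $n_1$ and $n_2$ vertices can be computed in expected time $O(n_1n_2)$. The same bound holds for a largest common subtree of two trees, and hence for subtree isomorphism.

Repeated subtrees save enough time to pay for one logarithmic factor in the matching algorithm (Lemma 4). We therefore design a matching algorithm with only one such factor.

A *transshipment instance* is a digraph $(V,E)$ without loops or parallel arcs, with at most $n$ vertices and $m$ arcs. It has positive integer costs $c_e$ and integer demands $b_v$, all of size $n^{O(1)}$. We seek a cheapest nonnegative flow with net inflow $b_v$ at each $v$, and we assume that one exists. The dual problem is
$$\max\ b^Ty\quad\text{subject to}\quad s_{uv}(y):=c_{uv}+y_u-y_v\ge0\quad(uv\in E).$$

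**Theorem 2.** Integral optimal primal and dual solutions of a transshipment instance can be computed in expected time $O(m\log n+n^{1.91})$. In particular, the $n\times n$ assignment problem with polynomially bounded integer costs takes expected time $O(n^2\log n)$.

A subgraph $H\subseteq U$ is *$k$-isometric* if $d_H(x,y)=d_U(x,y)$ whenever $x,y\in V(H)$ and $d_U(x,y)\le k$. Let $k^*(n)$ be the least integer such that, for all $k\ge k^*(n)$, every minimum and minimal $k$-isometric-universal graph for two trees on at most $n$ vertices is a tree. In [3] it is proved that $\lfloor (n-8)/3\rfloor<k^*(n)\le n-1$, and conjectured that $k^*(n)=n/2+o(n)$.

**Theorem 3.** $n/2-O(n^{2/3})\le k^*(n)\le\lfloor n/2\rfloor$.

We do not derandomize Theorem 1, and we claim no lower bound on running time. See [1] for a reduction from Orthogonal Vectors to subtree isomorphism.

## 2. Results that we use

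**Fact A** ([3, §2.1–2.2]). Every minimum and minimal isometric-universal graph for two trees is a tree. For two forests, take a maximum-weight matching between their components, with weights $\operatorname{lcs}$. Gluing each matched pair along a largest common subtree gives a minimum isometric-universal graph.

**Fact B** ([7, 5, 4]). Integral optimal primal and dual solutions of a transshipment instance can be computed in time $(m+n)^{1+o(1)}$.

**Fact C** (dynamic min-ratio cut, [4, Definition 5.2 and Theorem 5.4], after rescaling). For some $\kappa=n^{o(1)}$, which we take to be at least 3, there is a deterministic data structure with the following properties. It stores a connected undirected multigraph of size $n^{O(1)}$, capacities $\omega_e\in[n^{-O(1)},n^{O(1)}]$, a vector $d\perp\mathbf 1$, potentials $y$, and a threshold $\varepsilon$. Write $\|z\|_\omega=\sum_{uv}\omega_{uv}|z_u-z_v|$.

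* After almost-linear initialization, one can insert or delete an edge, add a multiple of $\mathbf 1_u-\mathbf 1_v$ to $d$, or read $y_v$, in amortized time $n^{o(1)}$.
* When $d\ne0$, it provides numbers $\Gamma<0<W$ such that, for an implicit vertex set $C$,
$$d^T\mathbf 1_C=\Gamma,\qquad\|\mathbf 1_C\|_\omega\le W,\qquad\frac\Gamma W\le\frac1\kappa\min_z\frac{d^Tz}{\|z\|_\omega}.$$
* A *toggle* of length $0<\eta\le1/W$ adds $\eta\mathbf 1_C$ to $y$. It reports a set of edges that includes every edge for which $\omega_{uv}(y_u-y_v)$ has changed by at least $\varepsilon$ since its insertion or last report. Over $\tau$ toggles, the time and the number of reports are at most $\tau n^{o(1)}/\varepsilon$.

## 3. Theorem 2 implies Theorem 1

The dynamic program follows [8], and the treatment of deleted columns follows [11]. Repeated subtrees were also exploited in [14].

For a non-leaf vertex $u$ of a rooted tree, let $p_u$ be its number of children. Let $a_u$ be the number of isomorphism types among the rooted subtrees at those children. Let $\ell_u$ be the total size of those subtrees, excluding a largest one.

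**Lemma 4.** In a rooted tree with $n$ vertices, $\sum_ua_u\log p_u=O(n)$ and $\sum_u\sqrt{\ell_u}=O(n)$.

*Proof.* Suppose that the $p$ children of a vertex have $a$ types, with multiplicities $m_1,\dots,m_a$. The number of ways to order their types is
$$\frac{p!}{\prod m_i!}\ge\frac{p!}{(p-a+1)!}\ge(p!)^{(a-1)/p}\ge p^{(a-1)/2}.$$
The product of these multinomial coefficients over all vertices counts the ordered trees isomorphic to our tree. It is therefore at most $4^n$. Thus $\sum(a_u-1)\log_2p_u\le4n$, and clearly $\sum\log_2p_u\le n$.

For the second sum, fix $x\ge1$ and call a vertex *large* if its subtree has at least $x$ vertices. The large vertices form a tree with at most $n/x$ leaves, so at most $n/x$ vertices have two or more large children. Any other vertex with $\ell_u\ge x$ is large, and the subtrees counted in $\ell_u$ are maximal subtrees of size less than $x$. Such subtrees are pairwise disjoint. Hence at most $2n/x$ vertices have $\ell_u\ge x$. Summing over $x=1,2,4,\dots$ proves the bound. ∎

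**Lemma 5.** Let $M$ be a $p\times q$ matrix of nonnegative integers with $a$ distinct rows. Suppose that all entries outside one given row are at most $\ell$. In expected time
$$O\big(q\,(p+a\log p+\sqrt\ell)\big)$$
one can find a maximum-weight matching and, for every column, the maximum weight of a matching avoiding that column.

*Proof.* An *optimal pair* is a matching together with numbers $\alpha_i,\beta_j\ge0$ such that $\alpha_i+\beta_j\ge M_{ij}$ for all $i,j$ and $\sum\alpha_i+\sum\beta_j$ equals the weight of the matching. Matched entries are then tight, and unmatched rows and columns have value zero.

One phase of the Hungarian method updates an optimal pair after a row is added. It has at most $\min(p,q)+1$ iterations of cost $O(p+q)$, so it takes time $O(pq)$.

An optimal pair also gives all column-avoiding values in time $O(pq)$. Deleting an unmatched column loses nothing. After deleting a matched column $j$, some best matching arises by switching one alternating path that starts at $j$. The loss is $\beta_j$, plus $\alpha_i+\beta_{j'}-M_{ij'}$ for each newly matched entry, plus $\alpha_i$ if the path ends in a row $i$. All these terms are nonnegative. One single-sink Dijkstra computation on the at most $\min(p,q)$ matched rows therefore finds every loss.

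So it suffices to find an optimal pair with the exceptional row removed. This is a transshipment problem:

* Rows have supply 1 and columns have demand 1.
* A dummy row $0$ has supply equal to the number of columns. A dummy column $0$ has demand equal to the number of rows. All dummy entries are zero.
* Arc $ij$ has cost $\ell+1-M_{ij}$.

An optimal dual gives numbers with $\alpha'_i+\beta'_j\ge M_{ij}$, dummies included. Then $\alpha_i=\alpha'_i+\beta'_0$ and $\beta_j=\beta'_j+\alpha'_0$ complete the optimal flow to an optimal pair.

If $\ell\ge p^4$, simply add the rows one at a time, in time $O(p^2q)=O(q\sqrt\ell)$. Otherwise let $\mu=\min(p,q)$ and $N=\max(p,q)$, so that all entries are less than $N^4$.

*Case $\mu\le N^{0.95}$.* Suppose that $p\le q$; otherwise interchange rows and columns. Keep only the $\mu+1$ largest entries of each row, using linear-time selection. Discard the columns with no kept entry, and give them $\beta_j=0$. Fact B, with vertex bound $\Theta(\mu^2+\sqrt N)$, solves the remaining instance in time $(\mu^2+\sqrt N)^{1+o(1)}=O(pq)$.

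A row that lost entries has a kept entry in an unmatched column. Its value $\alpha_i$ is at least that entry, and hence at least every entry it lost. So the pair is optimal for the whole matrix.

*Case $\mu>N^{0.95}$.* Identify equal rows by radix sort in time $O(pq)$, and merge them, adding their supplies. There are now $O(aq)$ arcs. Theorem 2 takes expected time $O(aq\log N+N^{1.91})=O(aq\log p+pq)$. ∎

*Proof of Theorem 1.* First consider two trees, and root $T_1$. For $u\in T_1$, $v\in T_2$ and $x\in N(v)\cup\{\varnothing\}$, let $D(u,v,x)$ be the largest order of a subtree of $T_1$ with top vertex $u$ that embeds in $T_2-x$ with $u\mapsto v$. Then $\operatorname{lcs}(T_1,T_2)=\max_{u,v}D(u,v,\varnothing)$.

Form the matrix whose rows are the children $u'$ of $u$, whose columns are the neighbours $v'$ of $v$, and whose entries are $D(u',v',v)$. Then $D(u,v,x)$ is one plus the maximum weight of a matching avoiding column $x$. If the matrix is empty, this value is 1.

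Isomorphic child subtrees give equal rows. Outside the row of a largest child subtree, all entries are at most $\ell_u$. Processing $u$ from the leaves upward, Lemmas 4 and 5 bound the expected time by
$$O\Big(|T_1||T_2|+\sum_v\deg v\cdot\sum_u\big(p_u+a_u\log p_u+\sqrt{\ell_u}\big)\Big)=O(|T_1||T_2|).$$
We recover the subtree top-down, solving at most one more matching problem for each pair $(u,v)$.

For forests, doing this for all pairs of components costs $O(n_1n_2)$. It remains to solve the matching problem of Fact A. Its matrix has $p\le n_1$ rows, $q\le n_2$ columns, and entries at most $n_1$. Join the components of $F_1$ to a new root. Lemma 4 shows that the number $a$ of distinct rows satisfies $a\log p=O(n_1)$. So Lemma 5 again takes expected time $O(n_1n_2)$. ∎

## 4. Proof of Theorem 2

We follow the dual central path in $O(\delta^{-1}\log n)$ steps, where $\delta\approx n^{-0.01}$. In one step only $O(\delta^2m)$ slacks change by a constant factor. We make a step cost $\delta^2m\,n^{o(1)}$, so that all steps together cost $O(m)$.

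To do this, we hide most arcs behind a few *guard* arcs, and reveal an arc only when one of its guards moves. Assigning guards costs constant time per arc and is done $O(\log n)$ times per arc on average.

The two-stage path is classical [13]. The descent by cuts follows [4]. The certificates adapt the spanner clustering of [2], and their renewal uses a dyadic schedule as in robust interior point methods [12].

### 4.1 The path

By Fact B we may assume that $n$ is large and $m\ge n^{1.9}$. Let the integer $R=n^{O(1)}$ bound the costs and $\|b\|_1$.

Add a *hub* $o$ with demand zero, joined to every vertex in both directions by arcs of cost $nR$. No optimal flow uses the hub. Otherwise its difference from a hub-free feasible flow would contain a cycle that saves $2nR$ at the hub and costs less than $nR$ elsewhere. From now on $E$ and $m$ include the hub arcs.

All functions of $y$ below are invariant under adding constants, so we normalize $y_o=0$. The hub constraints imply $|y_v|\le nR$ and $s_e\le S:=3nR$. Put
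$$L=\lfloor0.01\log_2n\rfloor,\qquad\delta=2^{-L-2},\qquad K=\delta^2m=\Omega(n^{1.88}),\qquad\theta_{\max}=(mS)^4.$$
Let $\sigma$ be the largest power of two not exceeding $(mS)^{-8}$.

Let $\mathcal D$ be the polytope where all slacks are at least $\sigma$. Let $\mathcal N$ be the set of points whose coordinates are multiples of $\sigma^2$ and whose slacks are all at least $\sigma/2$. Then $|\mathcal N|=e^{O(n\log n)}$.

For feasible $y$, let $\hat y$ be $(1-2\sigma)y$ rounded to the nearest multiples of $\sigma^2$. Since $c_e\ge1$, we have $s_e(\hat y)\ge(1-2\sigma)s_e(y)+\sigma$. This gives the following rounding property.

**(R)** We have $\hat y\in\mathcal D\cap\mathcal N$. If $\|g\|_1\le2\theta_{\max}R$, $w\ge0$ and $\sum w_e\le2m$, then replacing $y$ by $\hat y$ increases $g^Ty+\sum w_e\ln(S/s_e(y))$ by at most 1.

For $g\perp\mathbf 1$, define
$$F_g(y)=g^Ty+\sum_e\ln\frac S{s_e(y)},\qquad\operatorname{gap}_g(y)=F_g(y)-\min F_g.$$
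Let $\phi(\rho)=\rho-1-\ln\rho\ge0$. If $|\ln\rho|\ge\eta$ and $0\le\eta\le1$, then $\phi(\rho)\ge\eta^2/3$. Also
$$\gamma(\rho-1)\le\phi(\rho)+\gamma^2\qquad(|\gamma|\le1/2),\tag{1}$$
because the maximum of $\gamma(\rho-1)-\phi(\rho)$ over $\rho$ is $-\gamma-\ln(1-\gamma)$.

**Lemma 6.** Let $y^*$ minimize $F_g$, and put $\rho_e=s_e(y)/s_e(y^*)$. Then $\operatorname{gap}_g(y)=\sum_e\phi(\rho_e)$. For $|\gamma|\le1/2$,
$$\operatorname{gap}_{(1+\gamma)g}(y)\le2\operatorname{gap}_g(y)+2\gamma^2m.$$

*Proof.* Stationarity gives $g^T(y-y^*)=\sum(\rho_e-1)$. Hence
$$F_{(1+\gamma)g}(y)-F_{(1+\gamma)g}(y^*)=\sum_e\big(\phi(\rho_e)+\gamma(\rho_e-1)\big).$$
Taking $\gamma=0$ gives the identity. By (1), the sum lies between $-\gamma^2m$ and $2\operatorname{gap}_g(y)+\gamma^2m$ for every $y$. ∎

The algorithm has two *runs*, each with $O(\delta^{-1}\log n)$ steps and its own clock $t=0,1,\dots$

1. Use $g_t=-(1-\delta)^t\nabla F_0(0)$, until $\|g_t\|_1\le1/S$.
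2. Use $g_t=-\theta_tb$ with $\theta_t=(1+\delta)^t/(RS)$, until $\theta_t\ge\theta_{\max}$.

We maintain
$$y_t\in\mathcal D\cap\mathcal N,\qquad\operatorname{gap}_{g_t}(y_t)\le10K.\tag{2}$$
The first run starts at $y_0=0$, which has gap zero. Every step will return a point with gap at most $9K$. The second run starts at the last point of the first. This change of objective increases the gap by at most 2, so (2) still holds.

### 4.2 Certificates

For $y,y'\in\mathcal N$ and $1\le j\le L$, let $Z_j(y,y')$ be the set of arcs whose slacks at $y$ and $y'$ differ by a factor greater than $1+1/(100j^2)$. Let $\mathcal Z$ consist of the following functions $E\to[0,1]$:

* the constant 1;
* the indicators of all sets $Z_j(y,y')$;
* the functions $e\mapsto\ln(S/s_e(y))/\ln(2S/\sigma)$ for $y\in\mathcal N$.

Then $|\mathcal Z|=e^{O(n\log n)}$. Our estimates hold for all of $\mathcal Z$ at once. They therefore remain valid although later iterates depend on earlier random choices.

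**Lemma 7.** Given $B\subseteq E$ and $y\in\mathcal N$, in time $O(|B|+n^{1.8})$ one can assign to each $e\in B$ a *certificate* $(h_1,h_2,h_3)\in B^3$ such that

(a) the function $s_e-s_{h_1}+s_{h_2}-s_{h_3}$ is constant, and $s_{h_i}(y)\le2s_e(y)$ for each $i$.

Let $\operatorname{load}(h)$ count the occurrences of $h$ in these certificates. With probability $1-O(n^{-0.02}\log n)$, both of the following hold.

(b) At most $n^{1.87}$ arcs have positive load.

(c) For every $\zeta\in\mathcal Z$, we have $\big|\sum_h\operatorname{load}(h)\zeta(h)-3\sum_{e\in B}\zeta(e)\big|\le K/\ln^2n$.

*Proof.* Split the vertices into $O(n/k)$ groups of size at most $k=\lceil n^{0.3}\rceil$. Partition $B$ into *cells* according to the group of the tail, the group of the head, and $\lfloor\log_2s_e(y)\rfloor$. There are $O((n/k)^2\log n)$ cells, each with at most $k^2$ arcs.

Treat the cells independently. In a cell, order the heads uniformly at random, and let $p(u)$ be the first out-neighbour of the tail $u$. Group the arcs $uv$ into classes according to the pair $(p(u),v)$. Choose a uniformly random representative $u'v$ in each class. Give $uv$ the certificate
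$$\big(u\,p(u),\ \ u'p(u),\ \ u'v\big).$$
Since $p(u')=p(u)$, all three arcs lie in the cell, and (a) follows. With table lookup for logarithms and radix sorting, the time is $O(1)$ per arc and $O(k)$ per cell.

For (b), at most $k$ arcs of a cell occur in the first two positions, and one arc per class occurs in the third. At most $k^{3/2}$ classes have $p(u)$ among the first $\sqrt k$ heads. If $u$ has out-degree $r$ in the cell, the expected position of $p(u)$ is at most $2k/r$. By Markov's inequality, $u$ contributes at most $2\sqrt k$ further classes in expectation. The expected number of loaded arcs is thus $O(k^{3/2})$ per cell and $O(n^{1.85}\log n)$ in total. Markov's inequality gives (b).

For (c), every arc has expected load exactly 1 in each position:

* In the first position, $uv$ is used $\deg u$ times with probability $1/\deg u$, where degrees are taken within the cell.
* In the third position, given $p$, an arc in a class of size $r$ is used $r$ times with probability $1/r$.
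* Consequently, given $p$, the arc $u'p(u')$ has expected load $\deg u'$ in the second position. Also, $p(u')$ is a uniformly random out-neighbour of $u'$.

So $\sum\operatorname{load}(h)\zeta(h)$ has mean $3\sum_B\zeta$. The cells contribute independently, and the squares of their ranges sum to at most $9k^2m$. Hoeffding's inequality bounds the failure probability for one $\zeta$ by
$$2\exp\Big(-\frac{2K^2}{9k^2m\ln^4n}\Big)\le\exp(-n^{1.2}).$$
A union bound over $\mathcal Z$ finishes the proof. ∎

For each loaded arc we store the list of certificates containing it. Over all steps, the probability that (b) or (c) ever fails is $o(1)$. We assume for now that neither does.

### 4.3 Renewing certificates

At time $t$ we apply Lemma 7 to $y_t$ and a set $B_t$, defined as follows.

If $2^L$ divides $t$, put $B_t=E$ and $A(t)=\{t\}$. Otherwise let $2^\nu$ be the largest power of two dividing $t$. Call $j=L-\nu$ the *level* of $t$, and put
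$$t^-=t-2^\nu,\qquad A(t)=A(t^-)\cup\{t\},\qquad Z_t=Z_j(y_{t^-},y_t).$$
Let $B_t$ consist of the arcs that have a certificate, made at a time in $A(t^-)$, which meets $Z_t$.

The set $A(t)$ contains one multiple of $2^L$. Its other members have distinct levels, all at most $j$. Thus $|A(t)|\le j+1\le L+1$.

At time $t$, the *guards* of an arc $e$ are the arcs in those certificates of $e$ that were made at times in $A(t)$. From now on, $\operatorname{load}(h)$ denotes the sum of the loads of $h$ over these times. There are at most $(L+1)n^{1.87}=O(K)$ guards in total.

**Lemma 8.** Let $y$ be any vector such that $|\ln(s_h(y)/s_h(y_t))|\le1/50$ for every guard $h$ of $e$. Then $s_e(y)\ge\sigma/2$.

*Proof.* Let $i$ be the latest time in $A(t)$ with $e\in B_i$. The certificate of $e$ made at time $i$ avoids $Z_{t'}$ for every later $t'\in A(t)$. Between $y_i$ and $y_t$, the log-slack of each of its arcs therefore changes by at most $\sum_j1/(100j^2)<1/50$. By Lemma 7(a),
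$$|s_e(y)-s_e(y_i)|\le6\big(\exp(1/25)-1\big)s_e(y_i)\le s_e(y_i)/2.$$
Finally, $s_e(y_i)\ge\sigma$. ∎

**Lemma 9.** As long as (2) holds, computing all sets $B_t$ and their certificates takes total time $O(m\log n)$.

*Proof.* Let $t$ have level $j$. Then $g_t=(1+\gamma)g_{t^-}$ with $|\gamma|\le2^{-j}$, and $K\le4^{-j}m$. By Lemma 6, both $y_t$ and $y_{t^-}$ have gap $O(4^{-j}m)$ for $g_t$. Each arc of $Z_t$ contributes $\Omega(j^{-4})$ to one of these two gaps. Hence $|Z_t|=O(j^44^{-j}m)$.

To find $B_t$, test each of the $O(K)$ arcs loaded at a time in $A(t^-)$ for membership in $Z_t$, and read the lists of those that belong. By Lemma 7(c), these lists have total length at most $j(3|Z_t|+K)=O(j^54^{-j}m)$.

Among $2^L$ consecutive times, $2^{j-1}$ have level $j$. Their total cost, including the one time with $B_t=E$, is
$$O\Big(m+2^LK+m\sum_jj^52^{-j}\Big)=O(m).$$
There are $O(\log n)$ such blocks. ∎

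### 4.4 A sparse barrier

Fix $t$ and write $g=g_{t+1}$. Let
$$\beta_e=\frac{|\{i\in A(t):e\in B_i\}|}{L+1}\in[0,1].$$
Draw $r=\lceil n^{1.5}\rceil$ arcs independently and uniformly, and let $N_e$ be the number of times $e$ is drawn. Define
$$w_e=\frac{\operatorname{load}(e)}{3(L+1)}+\frac mrN_e(1-\beta_e),\qquad\tilde F(y)=g^Ty+\sum_ew_e\ln\frac S{s_e(y)}.$$
Only $O(K)$ weights are nonzero. They can be computed in time $Kn^{o(1)}$, by storing with each arc the times at which it was certified.

Let $\zeta\in\mathcal Z$. By Lemma 7(c), the first terms of the weights contribute $\sum\beta_e\zeta(e)\pm K/\ln^2n$ to $\sum w_e\zeta(e)$. By Hoeffding's inequality, the second terms contribute $\sum(1-\beta_e)\zeta(e)\pm K/\ln^2n$, except with probability $2\exp(-2r\delta^4/\ln^4n)\le\exp(-n^{1.2})$. We may therefore assume that this holds for all $\zeta$ and all steps.

It follows that $\sum w_e\le2m$ and that $|\tilde F-F_g|=O(K/\log n)$ on $\mathcal N$. Rounding a point of $\mathcal D$ to $\mathcal N$ changes each log-slack by at most $2\sigma$. Hence
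$$|\tilde F-F_g|\le K\quad\text{on }\mathcal D.\tag{3}$$

For the analysis, let $\tilde y$ minimize $\tilde F$ on $\mathcal D$. Optimality gives $\nabla\tilde F(\tilde y)^T(y_t-\tilde y)\ge0$, and Lemma 6 gives $\operatorname{gap}_g(y_t)\le22K$. With (3), these yield
$$\sum_ew_e\,\phi\Big(\frac{s_e(y_t)}{s_e(\tilde y)}\Big)\le\tilde F(y_t)-\tilde F(\tilde y)\le24K.\tag{4}$$

### 4.5 One step

**Lemma 10.** In time $Kn^{o(1)}$ one can compute $y_{t+1}\in\mathcal D\cap\mathcal N$ with $\operatorname{gap}_g(y_{t+1})\le9K$.

*Proof.* We maintain a point $y$, a set $X$ of *revealed* arcs, and a set $I$ of *active* guards. Initially $y=y_t$, all guards are active, and $X$ consists of the hub arcs and the support of $w$. In particular, $X$ contains every guard. With $\Lambda=\ln^4n$, define
$$\Phi(y)=\Lambda\Big[\tilde F(y)-\tilde F(\tilde y)+\frac14\sum_{h\in I}w_h\,\phi\Big(\frac{s_h(y_t)}{s_h(y)}\Big)\Big]+\sum_{e\in X}\Big(\ln\frac S{s_e(y)}+\frac\sigma{s_e(y)}\Big).$$
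The sum over $I$ penalizes the movement of guards. Dropping a guard's penalty will pay for revealing the arcs it guards.

Up to an additive constant,
$$\Phi(y)=\Lambda g^Ty+\sum_{e\in X}f_e(s_e(y)),\qquad f_e(s)=-P_e\ln s+Q_e/s,$$
where $P_e\ge1+\frac34\Lambda w_e$ and $Q_e>0$. Put
$$z_e(s)=P_e+Q_e/s\ge1,\qquad\omega_e(s)=\sqrt{z_e(s)}/s.$$
Then $0\le f_e''\le2\omega_e^2$.

**Algorithm.** For each $e\in X$, store a recorded slack $\bar s_e$, initially exact. Run Fact C on $X$ with $\varepsilon=1/(100\kappa)$, capacities $\bar\omega_e=\omega_e(\bar s_e)$, and
$$d=\Lambda g+\sum_{e\in X}f'_e(\bar s_e)\nabla s_e.$$
While $d\ne0$ and $\Gamma/W\le-1/(4\kappa)$, toggle with length $\varepsilon/W$ and process each reported arc $h$ as follows.

1. Set $\bar s_h=s_h(y)$.
2. If $h\in I$ and $s_h(y)$ differs from $s_h(y_t)$ by a factor greater than $1.01$, *retire* $h$. That is, remove $h$ from $I$, and add every unrevealed arc guarded by $h$ to $X$ and to the data structure, with its exact slack.
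3. Reinsert $h$ with its new capacity, and update $d$.

When the loop stops, output $y_{t+1}=\hat y$.

**Feasibility.** Before a toggle, $\bar\omega_e|s_e-\bar s_e|\le\varepsilon$ for all $e\in X$. The toggle has $\bar\omega$-norm at most $\varepsilon$, so throughout it $\bar\omega_e|s_e-\bar s_e|\le2\varepsilon$. Since $\bar\omega_e\ge1/\bar s_e$, it follows that
$$|s_e/\bar s_e-1|\le2\varepsilon,\qquad0.9\le\omega_e(s_e)/\bar\omega_e\le1.1,\qquad|f'_e(s_e)-f'_e(\bar s_e)|\le6\varepsilon\bar\omega_e.\tag{5}$$
Thus revealed arcs keep positive slack. Active guards always satisfy $|\ln(s_h(y)/s_h(y_t))|\le1/100+3\varepsilon\le1/50$. All guards of an unrevealed arc are active. By Lemma 8, its slack is at least $\sigma/2$, up to and including the moment it is revealed.

Hence $y$ is always strictly feasible. By (R), $\tilde F(y)\ge\tilde F(\hat y)-1\ge\tilde F(\tilde y)-1$, and so $\Phi\ge-\Lambda$.

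**Time.** Initially $\Phi=O(\Lambda K)$, by (4). By (5), a toggle changes $\Phi$ by at most
$$-\varepsilon/(4\kappa)+6\varepsilon^2=-19\varepsilon^2.$$
Retiring $h$ removes a term of size $\Omega(\Lambda w_h)=\Omega(\operatorname{load}(h)\ln^3n)$. It adds at most $\operatorname{load}(h)$ terms, each of size $O(\ln n)$. So it decreases $\Phi$ by $\Omega(\operatorname{load}(h)\ln^3n)$.

There are therefore $Kn^{o(1)}$ toggles, and the retired guards have total load $O(K\ln n)$. In particular, $|X|=O(K\ln n)$. The bound on $\Phi$ also bounds every term $\sigma/s_e$, so all slacks are at least $n^{-O(1)}$. All capacities thus lie in $[1/S,n^{O(1)}]$, and Fact C gives total time $Kn^{o(1)}$.

Capacities, step lengths and $d$ may be rounded to $O(\log n)$ bits. Because the hub arcs are present, a zero-sum error of at most $n^{-c}$ per coordinate of $d$ changes $d^Tz$ by at most $Sn^{-c}\|z\|_{\bar\omega}$. For a large constant $c$, the constants in this proof absorb these errors.

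**Accuracy.** At termination, $d^Tz\ge-\frac14\|z\|_{\bar\omega}$ for all $z$. Let $y'$ be any point with positive slacks on $X$. Put $\rho_e=s_e(y')/s_e(y)$ and $z_e=z_e(s_e(y))$. By (5),
$$\nabla\Phi(y)^T(y'-y)\ge-\frac12\sum_{e\in X}\sqrt{z_e}\,|\rho_e-1|.$$
Direct calculation gives
$$f_e(\rho s)-f_e(s)-f_e'(s)(\rho s-s)=P_e\phi(\rho)+\frac{Q_e}s\big(\phi(\rho)+\phi(1/\rho)\big)\ge z_e(s)\phi(\rho).$$
By (1) with $\gamma=\pm1/(2\sqrt{z_e})$, we have $z_e\phi(\rho_e)-\frac12\sqrt{z_e}\,|\rho_e-1|\ge-\frac14$. Therefore
$$\Phi(y)\le\Phi(y')+|X|/4.\tag{6}$$

Take $y'=\tilde y$. By (4), $\Phi(\tilde y)\le6\Lambda K+O(K\ln^2n)$. Hence $\tilde F(y)\le\tilde F(\tilde y)+6K+o(K)$. By (R) and (3),
$$F_g(\hat y)\le\min_{\mathcal D}F_g+8K+o(K).$$
Applying (R) to the minimizer of $F_g$ shows that $\min_{\mathcal D}F_g\le\min F_g+1$. So $\operatorname{gap}_g(\hat y)\le9K$. ∎

### 4.6 Recovering exact solutions

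Let $X$ and $y$ be the final set and point in the last step of the second run. There $g=-\theta b$ with $\theta\ge\theta_{\max}$. Let $\mathrm{OPT}_X\ge\mathrm{OPT}$ be the optimal cost using only the arcs of $X$, which is finite because $X$ contains the hub arcs. Let $y^X$ be an optimal dual solution of this restricted instance.

Apply (6) to $y'=(1-\xi)y^X$, where $\xi=(mS)^{-2}$. Its slacks on $X$ lie in $[\xi,S]$. The barrier and penalty terms of $\Phi$ are nonnegative at $y$, and they total $O(\Lambda mS/\xi)$ at $y'$. Hence
$$b^T(y'-y)\le O\big(mS/(\xi\theta)\big)=o(1).$$
Also $|b^T(y^X-y')|$ and $|b^T(y-\hat y)|$ are $o(1)$. Thus
$$\mathrm{OPT}\ge b^T\hat y\ge\mathrm{OPT}_X-o(1).$$
Both optima are integers, so they are equal. Fact B applied to $X$ gives an optimal flow in time $Kn^{o(1)}$.

For $\lambda\in[0,1)$, the vector $\lfloor\hat y+\lambda\mathbf 1\rfloor$ is dual feasible, since the costs are integers. Its average objective value is $b^T\hat y>\mathrm{OPT}-1$. The best $\lambda$, found by sorting the fractional parts, therefore gives an integral optimal dual solution.

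By Lemmas 9 and 10, the total time is
$$O(m\log n)+\delta^{-1}Kn^{o(1)}=O(m\log n).$$
All the probabilistic estimates hold together with probability $1-o(1)$. We check primal feasibility, dual feasibility and equality of the two objective values in time $O(m)$. We restart if this check fails or the time bound is exceeded. This proves Theorem 2. ∎

## 5. Proof of Theorem 3

**Upper bound.** Let $k\ge\lfloor n/2\rfloor$, and let $U$ be a minimum and minimal $k$-isometric-universal graph for $T_1,T_2$. Identify the trees with their copies, so that $U=T_1\cup T_2$. Let $d_1,d_2$ be their metrics and let $X=V(T_1)\cap V(T_2)$. Since $U$ is minimum, $|X|\ge\operatorname{lcs}(T_1,T_2)$.

Suppose that $d_1$ and $d_2$ differ on $X$. Choose a pair $x,y$ on which they differ, with $\min(d_1(x,y),d_2(x,y))$ as small as possible. Say $d_1(x,y)<d_2(x,y)$. Since $T_2$ is $k$-isometric, $d_1(x,y)\ge k+1$. Both trees therefore contain a path on $k+2$ vertices, and $|X|\ge k+2$.

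No interior vertex $z$ of the $x$–$y$ path in $T_1$ lies in $X$. Otherwise the two metrics would agree on $x,z$ and on $z,y$, giving $d_2(x,y)\le d_1(x,y)$. Hence $|X|\le n-k\le k+1$, a contradiction.

So the metrics agree on $X$. In any path of $U$ between two vertices of one tree, each excursion through the other tree can be replaced by a path in the first tree that is no longer. Thus $U$ is isometric-universal. It is minimum and minimal as such, because isometric subgraphs are $k$-isometric. By Fact A, it is a tree.

**Lower bound.** Let $n$ be large, $n/4\le k\le n$, $t=\lceil n^{1/3}\rceil$ and $r=\lceil(k+3)/(t-3)\rceil\ge2$. By [9], there is a set $G$ of $t$ integers whose nonzero differences are all distinct, with $\min G=0$ and $D:=\max G=O(t^2)$.

Take a cycle on the vertices $0,1,\dots,D+2k+1$. Attach $r$ leaves to each vertex of $G\cup\{D+k+1\}$, and call the result $U$. Obtain $T_1$ by deleting $D+k+2,\dots,D+2k+1$, and obtain $T_2$ by deleting $D+1,\dots,D+k$. Both trees are $k$-isometric in $U$, since a path that leaves one of them and returns has length at least $k+1$.

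Put $x=D+2+(t+1)r$. Then $|T_1|=|T_2|=x+k$ and $|U|=x+2k$. We claim that every common subtree $Y$ has fewer than $x$ vertices.

The tree $Y$ is a caterpillar. If it has $j$ vertices of degree at least 3, then $|Y|\le\operatorname{diam}Y+1+jr$. For $j\le4$ this gives $|Y|\le D+k+4+4r<x$.

Suppose that $j\ge5$. View the spines of $T_1$ and $T_2$ as the intervals $[0,D+k+1]$ and $[-k-1,D]$. The positions of the $j$ branching vertices in the two spines are related by a translation or a reflection. At least three of these vertices have both positions in $G$. A nonzero translation maps at most one element of $G$ into $G$, and a reflection maps at most two. So the two positions always agree, and $j\le t$.

Let $z<z'$ be the extreme positions of branching vertices. A longest path of $Y$ passes through both. It extends at most $z+1$ edges beyond $z$, because it lies in $T_1$. It extends at most $D-z'+1$ edges beyond $z'$, because it lies in $T_2$. Thus $\operatorname{diam}Y\le D+2$ and $|Y|\le D+3+tr<x$, proving the claim.

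Every tree containing $T_1$ and $T_2$ therefore has more than $2(x+k)-x=|U|$ vertices. So no minimum $k$-isometric-universal graph for this pair is a tree. Finally, $x+k=2k+O(n^{2/3})$, which is at most $n$ for some $k=n/2-O(n^{2/3})$. ∎
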